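\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mor}{Mor}
\let\bb=\mathbb
\let\s=\mathcal
\let\wh=\widehat
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{The polynomial Waring problem for arbitrary nonsingular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Waring problem for polynomial rings asks how many $k$-th powers of forms of degree $d$ are needed to write every complex form of degree $kd$ in $n+1$ variables. We replace the sum of powers by an arbitrary nonsingular form $F$ of degree $k$, and we prove that $F$ represents all such forms, for all $d$, if and only if it has at least $k^n$ variables. We also show that, for $n\geq 2$, a smooth complete intersection of degrees $k_j\geq 3$ in $\bb{P}^{N-1}$ receives unobstructed maps of every degree from $\bb{P}^n$ if and only if $\sum k_j^n\leq N$.
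\end{abstract}

\maketitle

\section{Introduction}

The strong Waring problem for polynomial rings \cite[Problem 2]{FOS} asks how many $k$-th powers of forms of degree $d$ are needed to write every complex form $g$ of degree $kd$ in $n+1$ variables. A parameter count shows that $k^n$ powers are necessary for large $d$, and Brosch and Shapiro \cite{BS} recently proved that $k^n$ suffice. As in number theory, the diagonal equation is the first case of a more general question. Given any nonsingular form $F$ of degree $k$, when can one solve
\[
F(f_1,\ldots,f_N)=g
\]
for every $d$ and every $g$? We prove that the parameter count is the only obstruction, cf. \textbf{Theorem \ref{ThmUniv}}.

The corresponding geometric question concerns maps from $\bb{P}^n$ to the hypersurface $F=0$. For $n\geq 2$, the space of degree $d$ maps has nonnegative expected dimension for all $d$ exactly when $N\geq k^n$. We show that for $k\geq 3$ it has a generically smooth component of that dimension throughout this range, on every smooth hypersurface, cf. \textbf{Theorem \ref{ThmMaps}}. Both results extend to systems of forms.

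\subsection{Universal forms}

We work over $\bb{C}$, and we write $V=\bb{C}^N$. A \textbf{system} is a tuple $F=(F_1,\ldots,F_c)$ of forms on $V$ of degrees $k_1,\ldots,k_c\geq 2$. Let $\wh{X}\subset V$ and $X\subset \bb{P}^{N-1}$ be its zero loci. We call $F$ \textbf{nonsingular} if $dF_1,\ldots,dF_c$ are linearly independent at every nonzero point of $\wh{X}$. For $c=1$ this says that $dF$ vanishes only at the origin.

\begin{dfn}
A system $F$ is \textbf{$n$-universal} if, for every $d\geq 1$ and all forms $g_j\in \bb{C}[z_0,\ldots,z_n]$ of degrees $k_jd$, there are forms $f_1,\ldots,f_N\in\bb{C}[z_0,\ldots,z_n]$ of degree $d$ such that $F_j(f_1,\ldots,f_N)=g_j$ for $j=1,\ldots,c$.
\end{dfn}

\begin{thm}\label{ThmUniv}
Let $n\geq 1$. A nonsingular form of degree $k\geq 2$ in $N$ variables is $n$-universal if and only if $N\geq k^n$. If $n\geq 2$, then a nonsingular system of degrees $k_1,\ldots,k_c\geq 3$ is $n$-universal if and only if $N\geq \sum_j k_j^n$.
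\end{thm}

\begin{rmk}
Suppose that $F$ is a possibly singular form and that $\{dF=0\}$ has codimension at least $k^n$ in $V$. By Bertini's theorem, the restriction of $F$ to a general subspace of dimension $k^n$ is nonsingular. So $F$ is again $n$-universal.
\end{rmk}

\subsection{Maps to complete intersections}

Let $Y$ be a product of projective spaces and let $L$ be an ample line bundle on $Y$. For $F$ nonsingular, let $\Mor_L(Y,X)$ be the scheme of morphisms $f:Y\to X$ with $f^*\s{O}_X(1)\cong L$. We call $f$ \textbf{unobstructed} if $H^i(Y,f^*T_X)=0$ for all $i>0$. At such a point $\Mor_L(Y,X)$ is smooth of the \textbf{expected dimension}
\begin{align}\label{chi}
\chi(f^*T_X)=N h^0(L)-\sum_j h^0(L^{k_j})-1.
\end{align}

\begin{thm}\label{ThmMaps}
Let $F$ be a nonsingular system of degrees $k_1,\ldots,k_c\geq 3$, and let $Y$ be a product of projective spaces of total dimension $n\geq 2$. If $N\geq \sum_j k_j^n$, then for every ample $L$:
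\begin{enumerate}
\item $\Mor_L(Y,X)$ contains an unobstructed morphism;
\item the map $F:H^0(Y,L)^N\to \bigoplus_j H^0(Y,L^{k_j})$ is surjective.
\end{enumerate}
If $N<\sum_j k_j^n$, then both statements fail for all sufficiently high powers of $L$.
\end{thm}

\begin{rmk}\label{excess}
Near the threshold, one cannot ask that every component have the expected dimension. The Fermat hypersurface contains a linear space of dimension $\lfloor N/2\rfloor-1$, and the degree $d$ maps from $\bb{P}^n$ to this space depend on $\lfloor N/2\rfloor\binom{n+d}{n}-1$ parameters. For $k^n\leq N\leq 2k^n-2$ and large $d$, this exceeds \eqref{chi}. So Theorem \ref{ThmMaps} cannot be proved by bounding the dimension of the whole space of maps.
\end{rmk}

\subsection{Regular and free zeros}\label{zeros}

By a \textbf{graded ring} we mean a finitely generated graded $\bb{C}$-algebra $R$ which has $R_0=\bb{C}$ and is generated by $R_1$. A \textbf{zero} of $F$ over $R$ is an element $\varphi\in R_1\otimes V$ with $F(\varphi)=0$. These form a closed subscheme $Z(R)\subset R_1\otimes V$. Evaluating the Jacobian matrix of $F$ at a zero $\varphi$ gives a map of graded modules
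\[
\delta_{\varphi}:R\otimes V\to M(R):=\bigoplus_j R(k_j-1).
\]
We denote its kernel by $K$ and its cokernel by $Q$. The degree $1$ part of $\delta_\varphi$ is the differential of $\varphi\mapsto F(\varphi)$, so $K_1$ is the Zariski tangent space of $Z(R)$ at $\varphi$. We set
\[
h(R):=\dim M(R)_0=\sum_j \dim R_{k_j-1}.
\]

\begin{dfn}
A zero $\varphi$ is \textbf{regular} if $Q_1=0$, and \textbf{free} if $Q_0=0$. A \textbf{base point} of $\varphi$ is a closed point $y\neq 0$ of the cone $\Spec R$ with $\varphi(y)=0$.
\end{dfn}

Both conditions are open and pass to graded quotients of $R$. Free zeros are regular. Regular zeros have no base points, since the Jacobian matrix vanishes at the origin. Conversely, if $F$ is nonsingular and $\varphi$ has no base point, then $Q$ is supported at the vertex of $\Spec R$, so $Q_i=0$ for $i\gg 0$.

Theorem \ref{ThmMaps} will follow from the existence of one regular zero over the section ring of $L$. We degenerate $Y$ to a union of Segre varieties and build, one vertex at a time, a zero which is free on every piece. Each step has $N$ unknowns and at most $\sum k_j^n$ equations, with equality for the pieces $(\bb{P}^1)^n$. Since $F$ is fixed, we cannot make these equations transverse by perturbing them. Instead we keep the part already constructed general, and we show that this forces its extensions without base points to be free.

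\subsection{Further history and context}

Fr\"oberg, Ottaviani and Shapiro \cite{FOS} proved that a general form of degree $kd$ is a sum of $k^n$ powers, and \cite[Thm. 1]{BS} extends this to all forms. For $n\geq 2$ and $k\geq 3$, the proof in \cite{BS} uses the symmetries of the Fermat form to construct a regular zero. By openness this also handles a very general $F$, but not a prescribed one. The reduction to a regular zero, and the use of a quadratic weight to break the equations into unit squares, both appear in \cite{BS}.

The new content of our theorems is the range $n\geq 2$, $k_j\geq 3$. A nonsingular quadratic form is a sum of squares, so the case $k=2$ of Theorem \ref{ThmUniv} is due to \cite{BS}. For $n=1$ we adapt the argument of \cite[\S 7]{BS}. It fixes a general point of a rational curve and prescribes the intersection with an anticanonical divisor, as do the curve counts of \cite[Thm. 1.2]{Man}, which cover a general binary form $g$. We do not treat systems which include quadrics.

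The number $k^n$ is the one in the Tsen--Lang theorem \cite{Lang} for the equation $F(f_1,\ldots,f_N)=gf_0^k$, but that theorem gives no control of $f_0$. For linear substitutions, the universality of forms of sufficiently high rank is a theorem of Kazhdan and Ziegler \cite{KZ}. Starr \cite[Thm. 1.3]{Starr} constructs families of Veronese varieties of the expected dimension on general hypersurfaces, with $N$ growing with $d$. For arbitrary smooth hypersurfaces, Browning and Yamagishi \cite{BY} use the circle method to prove that the space of degree $d$ maps from $\bb{P}^2$ is irreducible of the expected dimension when $N>2^k(k-1)(kd+1)$. Mishra \cite{Mis} studies these spaces for $\bb{P}^n$. By Remark \ref{excess}, conclusions of that strength are false at our threshold.

Lemma \ref{free} below is a higher-dimensional version of the fact that rational curves through a very general point are free \cite[\S II.3]{Kol}. Its proof uses the argument of Mumford's regularity bound \cite[Lecture 14]{Mum}, and an analogous statement for flags of linear spaces is \cite[Prop. 1.7]{Starr}. Free zeros on $\bb{P}^1\times\bb{P}^1$ are close relatives of the twisting quadric surfaces of Harris--Starr \cite{HS} and de Jong--Starr \cite{dJS}, who also glue such surfaces together.

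\section{Proofs}

Throughout, $F$ is nonsingular, and ``general'' means ``in some dense Zariski open subset.'' We quote the following result only for $k=2$.

\begin{lem}[\cite{BS}, Thm. 1]\label{BSlem}
Every complex form of degree $kd$ in $n+1$ variables is a sum of $k^n$ $k$-th powers of forms of degree $d$.
\end{lem}

We next dispose of binary forms.

\begin{lem}\label{binary}
A nonsingular form $F$ of degree $k\geq 2$ in $k$ variables is $1$-universal.
\end{lem}

\begin{proof}
Fix $d$, and let $z$ be a general point of the smooth hypersurface $A=\{F=1\}\subset V$. We claim that every $\varphi\in V[t]$ of degree at most $d$ with $\varphi(0)=z$ and $F(\varphi)=1$ is constant. Suppose that $\varphi$ has degree $e\geq 1$. Its homogenization has no zero on $\bb{P}^1$, so $dF(\varphi):\s{O}(e)^k\to\s{O}(ke)$ is surjective, and its kernel $\s{E}$ has degree $0$. Stratify the space of degree $e$ solutions by smooth varieties, and apply generic smoothness to evaluation at $0$. This shows that $H^0(\s{E})\to \s{E}|_0=T_zA$ is surjective. So $\s{E}$ has no negative summand and is therefore trivial. But $d\varphi/dt$ is a nonzero section of $\s{E}$ which vanishes at $\infty$. This proves the claim.

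Now send $(a_1,\ldots,a_d)\in V^d$ to the coefficients of $t,\ldots,t^{kd}$ in $F(z+\sum a_it^i)$. This map $\bb{C}^{kd}\to\bb{C}^{kd}$ is homogeneous for positive weights, and only the origin maps to $0$. So it is finite, hence surjective. Thus $F$ represents every binary form $g$ of degree $kd$ with $g(1,0)=1$. Any nonzero $g$ has this property after a linear change of coordinates, and $g=0$ is represented trivially.
\end{proof}

From now until the proof of the main theorems, we assume that
\begin{align}\label{standing}
n\geq 2,\qquad k_1,\ldots,k_c\geq 3,\qquad N=\sum_j k_j^n.
\end{align}
For a zero $\varphi'$, we write $K'$ for the kernel of $\delta_{\varphi'}$.

\begin{lem}\label{free}
Let $R$ be a graded ring, let $x\in R_1$ be a nonzerodivisor, and let $R'=R/xR$. Let $W\subset Z(R')$ be an open set of regular zeros $\varphi'$ which satisfy
\begin{align}\label{linsyz}
K'_i=R'_{i-1}K'_1\qquad\mbox{for all } i\geq 1.
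\end{align}
Then for general $\varphi'\in W$, every $\varphi\in Z(R)$ which lifts $\varphi'$ and has no base point is free.
\end{lem}

\begin{proof}
By regularity, $W$ is smooth. Partition its preimage in $Z(R)$ into finitely many smooth locally closed subvarieties. By generic smoothness, all of these are smooth over some dense open subset of $W$. So for general $\varphi'$ and \emph{every} lift $\varphi$, the map of tangent spaces $K_1\to K'_1$ is surjective. By \eqref{linsyz}, $K_i\to K'_i$ is then surjective for all $i\geq 1$. The snake lemma for multiplication by $x$ gives exact sequences
\[
K_{i+1}\to K'_{i+1}\to Q_i\xrightarrow{\;x\;}Q_{i+1}.
\]
Hence $Q_0$ injects into $Q_i$ for all $i\geq 0$. If $\varphi$ has no base point, then $Q_i=0$ for large $i$.
\end{proof}

We now introduce the rings to which this will be applied. A \textbf{cell} is a lattice polytope $C\subset\bb{R}^n$ which is isomorphic to a product $\Delta_{a_1}\times\cdots\times\Delta_{a_r}$ of standard simplices, with $r\geq 0$ and all $a_l\geq 1$. A \textbf{complex} $\Sigma$ is a finite polyhedral complex of cells, with support $|\Sigma|$. We identify a cell with the complex of its faces. The \textbf{face ring} $R_\Sigma$ has in degree $i>0$ the basis $\chi_i^m$, for $m\in\bb{Z}^n$ with $m/i\in|\Sigma|$. The product $\chi_i^m\chi_{i'}^{m'}$ is $\chi_{i+i'}^{m+m'}$ if $m/i$ and $m'/i'$ lie in a common cell, and is $0$ otherwise. For the empty complex, $R_\Sigma=\bb{C}$.

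The ring $R_\Sigma$ is generated by the elements $x_v:=\chi_1^v$ for $v$ a vertex, so we may write a zero as $\varphi=\sum_v x_v\varphi_v$ with $\varphi_v\in\wh{X}$. The face ring of a subcomplex is a quotient of $R_\Sigma$. Let
\[
Z^\circ(\Sigma)\subset Z(R_\Sigma)
\]
be the open subscheme of zeros whose restriction to every cell is free. It suffices to check this on the maximal cells.

For a cell $C$ as above, let $\s{R}$ be the $\bb{Z}^r$-graded polynomial ring with $a_l+1$ variables of degree $e_l$ for each $l$. Then $R_C$ is the Segre ring $\bigoplus_i\s{R}_{i\one}$, where $\one=(1,\ldots,1)$. So $h(C):=h(R_C)$ equals $\sum_j\prod_l\prod_{i=1}^{a_l}(k_j-1+i)/i$. The factor for $i=1$ is $k_j$, and the factors for $i\geq 2$ are at most $2k_j/3$. Thus, by \eqref{standing},
\begin{align}\label{hbound}
h(C)\leq \tfrac13N\ \mbox{ if }\dim C<n,\qquad h(C)\leq\tfrac23N\ \mbox{ if $\dim C=n$ and $C$ is not a cube},
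\end{align}
while $h(C)=N$ for the $n$-cube.

For a vertex $v$ of $C$, let $\partial_vC$ be the complex of faces of $C$ which do not contain $v$. We have $x_v=s_1\cdots s_r$, where $s_l\in\s{R}$ is a variable of degree $e_l$. The maximal cells of $\partial_vC$ are the facets $H_l$ corresponding to the rings $\s{R}/(s_l)$. Hence
\begin{align}\label{section}
R_{\partial_vC}=R_C/x_vR_C.
\end{align}
We say that $\Sigma$ is obtained from a subcomplex $\Sigma'$ by \textbf{attaching $C$ at $v$} if the cells of $\Sigma$ outside $\Sigma'$ are exactly the faces of $C$ which contain $v$.

\begin{lem}\label{attach}
In this situation, the restriction $Z^\circ(\Sigma)\to Z^\circ(\Sigma')$ is smooth of relative dimension $N-h(C)$. Its fibers are embedded in $V$ by $\varphi\mapsto\varphi_v$. The conormal space to the fiber at $\varphi$ is a subspace $U_C\subset V^*$ of dimension $h(C)$ which depends only on $\varphi|_C$. If $\varphi\in Z^\circ(\Sigma)$ is regular on $\Sigma'$, then it is regular.
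\end{lem}

\begin{proof}
By \eqref{section}, the kernel of $R_\Sigma\to R_{\Sigma'}$ is $x_vR_\Sigma\cong R_C(-1)$. So $Z(R_\Sigma)$ is cut out of $Z(R_{\Sigma'})\times V$ by $h(C)$ equations. Their derivative with respect to $\varphi_v$ is $\delta_{\varphi|_C}:V\to M(R_C)_0$, which is surjective by freeness. All the claims follow, with $U_C$ the annihilator of the kernel of this map.
\end{proof}

\begin{lem}\label{syz}
Let $C$ be a cell of positive dimension with a vertex $v$. Every $\varphi'\in Z^\circ(\partial_vC)$ is regular and satisfies \eqref{linsyz}.
\end{lem}

\begin{proof}
Put $\s{R}^l=\s{R}/(s_l)$. The Jacobian matrix at $\varphi'|_{H_l}$ defines a map of $\bb{Z}^r$-graded modules
\[
\delta^l:\s{R}^l\otimes V\to\bigoplus_j\s{R}^l((k_j-1)\one).
\]
By freeness it is surjective in degree $0$, hence in all degrees $\geq 0$. Its image is therefore the direct sum of the ideals $(\mathfrak{m}_1\cdots\mathfrak{m}_r)^{k_j-1}$, where $\mathfrak{m}_i$ is generated by the variables of degree $e_i$. Each such ideal is a tensor product of powers of maximal ideals of polynomial rings, and those powers have linear presentations. So $\s{K}^l:=\ker\delta^l$ is generated in degrees $0,e_1,\ldots,e_r$. In particular,
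\begin{align}\label{multi}
\s{K}^l_{\mathbf{a}}=\s{R}^l_{\mathbf{a}-\one}\,\s{K}^l_{\one}\qquad\mbox{for all }\mathbf{a}\geq\one.
\end{align}

Filter $\s{R}/(s_1\cdots s_r)$ by the ideals $I_l=(\sigma_l)$, where $\sigma_l=s_1\cdots s_{l-1}$ and $1\leq l\leq r+1$. Then $I_l/I_{l+1}\cong\s{R}^l(-\deg\sigma_l)$. The graded pieces of the degree $1$ part of $\delta_{\varphi'}$ are the maps $\delta^l$ in degrees $\one-\deg\sigma_l\geq 0$, and these are surjective. So $\varphi'$ is regular. Surjectivity on $I_2$ shows moreover that the restriction $K'_1\to\s{K}^1_\one$ is surjective. Reordering the factors, we see that $K'_1\to\s{K}^l_\one$ is surjective for every $l$.

Now let $i\geq 2$, and let $w\in K'_i$ lie in $I_l\otimes V$. Modulo $I_{l+1}$ we have $w=\sigma_l\kappa$, where $\kappa\in\s{K}^l$ has degree $i\one-\deg\sigma_l\geq\one$. By \eqref{multi}, $\kappa=\sum\nu_\alpha\kappa_\alpha$ for monomials $\nu_\alpha$ and elements $\kappa_\alpha\in\s{K}^l_\one$. Lift each $\kappa_\alpha$ to $w_\alpha\in K'_1$. Then $\sigma_l\nu_\alpha$ has degree $(i-1)\one$, and $w-\sum\sigma_l\nu_\alpha w_\alpha$ is an element of $K'_i$ lying in $I_{l+1}\otimes V$. Since $I_{r+1}=0$, repeating this step proves \eqref{linsyz}.
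\end{proof}

The pair $(Y,L)$ is toric. Its polytope $P\subset\bb{R}^n$ is a product of simplices, one for each factor of $Y$. A factor $\bb{P}^b$ on which $L$ has degree $d$ contributes a string of inequalities
\[
d\geq\xi_{a+1}\geq\cdots\geq\xi_{a+b}\geq 0.
\]
Order $\Lambda:=P\cap\bb{Z}^n$ coordinatewise. For $\xi\in P$, the coordinatewise roundings $\lfloor\xi\rfloor$ and $\lceil\xi\rceil$ lie in $\Lambda$.

Let $\s{P}$ be the subdivision of $P$ by the hyperplanes $\xi_i\in\bb{Z}$. It consists of the faces of the polytopes
\[
[u,v]:=\{\xi\in P: u\leq\xi\leq v\},\qquad u,v\in\Lambda,\quad v-u\in\{0,1\}^n.
\]
To describe $[u,v]$, group the indices $i$ with $u_i<v_i$ into blocks, according to their string and the value of $u_i$. A block $\{a,\ldots,b\}$ contributes the simplex $u_a+1\geq\xi_a\geq\cdots\geq\xi_b\geq u_a$, and the remaining inequalities of $P$ hold automatically. So $[u,v]$ is a cell, and
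\begin{align}\label{rounding}
|\partial_v[u,v]|=\{\xi\in[u,v]:\lceil\xi\rceil\neq v\},\qquad |\partial_u[u,v]|=\{\xi\in[u,v]:\lfloor\xi\rfloor\neq u\}.
\end{align}
For $v\in\Lambda$, set $v^-=\max(v-\one,0)$ and $C_v=[v^-,v]$. For a downward closed subset $D\subset\Lambda$, let $\s{P}_D$ be the subcomplex with support $\bigcup_{v\in D}C_v=\{\xi\in P:\lceil\xi\rceil\in D\}$.

\begin{lem}\label{order}
Let $D\subset \Lambda$ be downward closed, and let $v$ be minimal in $\Lambda\setminus D$.
\begin{enumerate}
\item $\s{P}_{D\cup\{v\}}$ is obtained from $\s{P}_D$ by attaching $C_v$ at $v$.
\item $\s{P}_D$ is obtained from $\partial_vC_v$ by a sequence of attachments.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{rounding}. For (2), list the elements $u\in\Lambda$ with $u\leq v$ and $u\not\geq v^-$ as $u^1,u^2,\ldots$, so that larger elements precede smaller ones. Consider the sets
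\[
A_q=|\partial_vC_v|\cup\{\xi\in P:\xi\leq v,\ \lfloor\xi\rfloor\in\{u^1,\ldots,u^q\}\}.
\]
Let $u=u^q$ and $u^+=\min(u+\one,v)$. Then $A_q\setminus A_{q-1}$ consists of the $\xi\in[u,u^+]$ with $\lfloor\xi\rfloor=u$. We claim that every other $\xi\in[u,u^+]$ lies in $A_{q-1}$. Indeed, either $\lfloor\xi\rfloor$ occurs earlier in the list, or $\lfloor\xi\rfloor\geq v^-$ and so $\xi\in C_v$. In the latter case $\xi\in|\partial_vC_v|$, because $u_i\leq v_i-2$ for some $i$, which gives $\lceil\xi\rceil\neq v$.

So by \eqref{rounding}, passing from $A_{q-1}$ to $A_q$ attaches $[u,u^+]$ at $u$. The last $A_q$ is the support of $\s{P}_{\{u:u<v\}}$. From there we reach $\s{P}_D$ by using (1).
\end{proof}

The cube is the one cell for which \eqref{hbound} leaves no room, and the next two lemmas concern it. Let $C=[0,1]^n$. We identify its vertices with subsets of $\{1,\ldots,n\}$, and we put
\[
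v=\{1,\ldots,n\},\qquad x=x_v,\qquad R'=R_C/xR_C,\qquad W=Z^\circ(\partial_vC).
\]
Lemma \ref{order}(1) with $P=C$ shows that $\partial_vC$ can be built by attaching the faces $C_u=[\emptyset,u]$ for $u\neq v$, in any order compatible with inclusion. So $W$ is smooth and equidimensional. We abbreviate $U_u:=U_{C_u}$, $G:=F_1$, and $k:=k_1$.

\begin{lem}\label{position}
Let $u\neq v$ be a vertex, and let $E$ be a set of at most $n$ vertices $w\neq v$ with $w\not\subset u$.
\begin{enumerate}
\item Outside a subset of $W$ of codimension at least $3^{n-1}-n+1$, the covectors $dG(\varphi_w)$, $w\in E$, are linearly independent modulo $U_u$.
\item If also $u\not\subset w$ for all $w\in E$, then the equations $dG(\varphi_w)\cdot\varphi_u=0$, $w\in E$, define a subset of $W$ of codimension at least $|E|$.
\end{enumerate}
\end{lem}

\begin{proof}
Attach the subsets of $u$ first. When a vertex $w\in E$ is attached, let $U'$ be the span of $U_u$ and the covectors for the earlier elements of $E$. This space is already determined, and $\dim U'\leq N/3+n-1$ by \eqref{hbound}. The map $dG:\wh{X}\to V^*$ is homogeneous and vanishes only at the origin, so it is finite. Thus the condition $dG(\varphi_w)\in U'$ confines $\varphi_w$ to a set of dimension at most $N/3+n-1$. On the other hand, $\varphi_w$ varies in a fiber of pure dimension at least $2N/3$, by Lemma \ref{attach}. So the condition has codimension at least $N/3-n+1\geq 3^{n-1}-n+1$. The later attachments give smooth maps, so the same bound holds in $W$. This proves (1).

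For (2), attach first all the vertices which do not contain $u$, and then $u$. Along the fibers of this last step, the differentials of our equations are the covectors $dG(\varphi_w)$ modulo $U_u$. So by (1), the equations have independent differentials outside a subset of codimension at least $3^{n-1}-n+1\geq n\geq|E|$.
\end{proof}

\begin{lem}\label{base}
Suppose that $n\geq 3$, and let $\varphi'\in W$ be general. Then no zero over $R_C$ which lifts $\varphi'$ has a base point. Neither does any zero of the form $\varphi'+xp$, with $0\neq p\in V$, over the polynomial ring $R'[x]$.
\end{lem}

\begin{proof}
Write $x_u=\prod_{i\in u}s_i\prod_{i\notin u}t_i$, and let $y_u\in\Spec R_C$ be the point where $x_u=1$ and the other vertex coordinates vanish. The group $\Gamma=\bb{G}_a^n$ acts by $t_i\mapsto t_i+\gamma_is_i$. It fixes each $s_i$, so it acts on $W$. Let $\Gamma_u$ be the subgroup where $\gamma_i=0$ for $i\notin u$. Any nonzero point of $\Spec R_C$ is carried to a multiple of $y_u$ by an element of $\Gamma_u$, where $u=\{i:s_i\neq 0\}$.

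For $\varphi'=\sum_{u\neq v}x_u\varphi_u\in W$, let $\varphi^0$ denote the same sum viewed in $(R_C)_1\otimes V$. Define closed subsets of $W$ by
\[
B_v=\{G(\varphi^0)=0\mbox{ in }R_C\},\qquad B_u=\{G(\varphi'+x\varphi_u)=0\mbox{ in }R'[x]\}\quad(u\neq v).
\]
Since $\varphi'$ has no base point, $x$ is nonzero at any base point of a lift. A base point over $R_C$ can thus be moved to $y_v$, which makes $\varphi_v=0$ and shows that $\varphi'\in\Gamma_vB_v$. A base point over $R'[x]$ gives $p=\varphi'(y)$ for some nonzero $y\in\Spec R'$. Moving $y$ to a multiple of $y_u$ then shows that $\varphi'\in\Gamma_uB_u$ for some $u\neq v$. Since $\dim\Gamma_u=|u|$, it suffices to prove that each $B_u$ has codimension greater than $|u|$.

First suppose that $u\neq\emptyset,v$. The coefficient of $xx_w^{k-1}$ in $G(\varphi'+x\varphi_u)$ is $dG(\varphi_w)\cdot\varphi_u$. The number of vertices $w$ incomparable with $u$ is $(2^{|u|}-1)(2^{n-|u|}-1)\geq 2^{n-1}-1\geq n$. By Lemma \ref{position}(2), $B_u$ has codimension at least $n>|u|$.

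Next let $u=\emptyset$. Since $n\geq 3$, the square $C_{\{1,2\}}$ belongs to $\partial_vC$. The spectrum of its ring is a nondegenerate quadric cone in $\bb{C}^4$, and the translates of this cone by multiples of $y_\emptyset$ are dense in $\bb{C}^4$. So on $B_\emptyset$, the form $G$ vanishes on the span of the $\varphi_w$ with $w\subset\{1,2\}$. In particular $dG(\varphi_{\{2\}})\cdot\varphi_{\{1\}}=0$, which is a condition of positive codimension by Lemma \ref{position}(2).

Finally let $u=v$, and write $v_i=v\setminus\{i\}$. For a vertex $w\neq v$ containing $i$, let $g_{i,w}$ be the coefficient of $x_{v_i}x_w^{k-1}$ in $G(\varphi^0)$. If a factorization of this monomial into vertex coordinates includes $x_{v_i}$, then all the other factors are $x_w$. Hence
\[
g_{i,w}=dG(\varphi_w)\cdot\varphi_{v_i}+(\mbox{terms not involving }\varphi_{v_i}).
\]
Choose a set $E$ of $n$ vertices $w\neq v$ containing $1$, which is possible since $2^{n-1}-1\geq n$. The $n+1$ functions $g_{1,w}$, $w\in E$, and $g_{2,v_3}$ vanish on $B_v$. The last of them does not involve $\varphi_{v_1}$, because $t_1$ divides $x_{v_1}$ but not $x_{v_2}x_{v_3}^{k-1}$.

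Either of $v_1,v_2$ can be attached last. So for $i=1,2$, the tangent space of $W$ contains the subspace $U_{v_i}^{\perp}$ along which only $\varphi_{v_i}$ varies. Apply Lemma \ref{position}(1), noting that $3^{n-1}-n+1>n$. Outside a subset of codimension greater than $n$, the $dg_{1,w}$ are independent on $U_{v_1}^\perp$, while $dg_{2,v_3}$ vanishes on $U_{v_1}^\perp$ and is nonzero on $U_{v_2}^\perp$. So there the $n+1$ differentials are independent, and $B_v$ has codimension at least $n+1$.
\end{proof}

\begin{lem}\label{extend}
For every cell $C\subset\bb{R}^n$ and every vertex $v$ of $C$, the restriction $Z^\circ(C)\to Z^\circ(\partial_vC)$ has dense image.
\end{lem}

\begin{proof}
If $C$ is a point, any nonzero point of $\wh{X}$ gives a free zero. Otherwise put $x=x_v$ and $R'=R_C/xR_C$. Let $\varphi'=\sum_{u\neq v}x_u\varphi_u\in Z^\circ(\partial_vC)$ be general. By Lemma \ref{syz}, we may use Lemma \ref{free} for any finite number of rings with hyperplane section $R'$.

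The ring $R_C$ is a free $\bb{C}[x]$-module on the monomials not divisible by $x$, and these multiply by rules of the form $\mu\mu'=x^e\mu''$. For $\tau\in\bb{C}$, let $R^\tau$ be the same module with the product $\mu\mu'=(\tau x)^e\mu''$. Then $R^0=R'[x]$. For $\tau\neq 0$, rescaling $x$ gives an isomorphism $R^\tau\cong R_C$ compatible with the maps to $R'$. So Lemma \ref{free} applies to all the $R^\tau$ at once. Let
\[
T=\Big\{(p,\tau)\in V\times\bb{C}:\ \varphi:=\sum_{u\neq v}x_u\varphi_u+xp\mbox{ is a zero over }R^\tau\Big\}.
\]
Since $F(\varphi)$ vanishes modulo $x$, the set $T$ is defined by $h(C)$ polynomial equations. It contains the origin, so
\begin{align}\label{dimT}
\dim T\geq N-h(C)+1.
\end{align}
It suffices to find a point of $T$ with $\tau\neq 0$ for which $\varphi$ has no base point.

First suppose that $C$ is not an $n$-cube. Then $N-h(C)\geq N/3\geq 3^{n-1}\geq n+1$ by \eqref{hbound}. A base point $y$ can be scaled so that $x(y)=1$, and then $p=-\sum_{u\neq v}x_u(y)\varphi_u$. So the points of $T$ having a base point form a set of dimension at most $\dim C+1\leq N-h(C)$. At a point with $\tau=0$ and no base point, $\varphi$ is free. The derivative of the equations with respect to $p$ is then surjective, so $T\cap\{\tau=0\}$ has dimension $N-h(C)$ there. By \eqref{dimT}, these two sets do not exhaust $T$.

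Next suppose that $C$ is an $n$-cube with $n\geq 3$. By symmetry we may take $v$ as in Lemma \ref{base}. Now $h(C)=N$, so by \eqref{dimT}, $T$ contains a point $(p,\tau)\neq 0$. By Lemma \ref{base}, the corresponding $\varphi$ has no base point, so it is free. Thus $\delta_\varphi:V\to M(R^\tau)_0$ is surjective, hence bijective. If $\tau=0$, then differentiating $F(\varphi'+xp)=0$ with respect to $x$ gives $\delta_\varphi(p)=0$, so $p=0$, a contradiction. Hence $\tau\neq 0$.

Finally suppose that $n=2$ and $C$ is a square. Here $R'=\bb{C}[x_0,x_1,x_2]/(x_1x_2)$ and $\varphi'=x_0\varphi_0+x_1\varphi_1+x_2\varphi_2$. The set $T$ contains the trivial solutions $\tau=0$, $p\in\bb{C}\varphi_0$, so we use a different family:
\[
R^{\tau,\lambda}=\bb{C}[x_0,x_1,x_2,x]/(q),\qquad q=x_1x_2-\tau x_0x-\lambda x^2.
\]
These rings have a common monomial basis. Compatibly with the maps to $R'$, the ring $R^{\tau,\lambda}$ is isomorphic to $R_C$ if $\tau\neq 0$, and to $R^{0,0}$ or $R^{0,1}$ otherwise. So Lemma \ref{free} again applies to all of them. By Lemma \ref{position}(2), we may also assume that $dG(\varphi_2)\cdot\varphi_1\neq 0$.

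Choose a complement $V'\subset V$ to the line $\bb{C}\varphi_0$. Asking that $\varphi=x_0\varphi_0+x_1\varphi_1+x_2\varphi_2+xp$ be a zero over $R^{\tau,\lambda}$ imposes $N$ equations on $(p,\tau,\lambda)\in V'\times\bb{C}^2\cong\bb{C}^{N+1}$. They vanish at the origin, so there is a nonzero solution.

Suppose that this solution has a base point $y$, so that $x(y)\neq 0$. View $\varphi$ as a linear map $\bb{C}^4\to V$. Then $G\circ\varphi$ vanishes on $\{q=0\}+\bb{C}y$. If $dq(y)\neq 0$, this set is dense in $\bb{C}^4$, contradicting $dG(\varphi_2)\cdot\varphi_1\neq 0$. If $dq(y)=0$, then $\tau=\lambda=0$ and $x_1(y)=x_2(y)=0$. This gives $p\in\bb{C}\varphi_0\cap V'=0$, again a contradiction.

So $\varphi$ has no base point and is free, and $\delta_\varphi$ is bijective in degree $0$. If $\tau=0$, then $\partial/\partial x_0$ is a derivation of $R^{\tau,\lambda}$, and applying it to $F(\varphi)=0$ gives $\delta_\varphi(\varphi_0)=0$. This is impossible, so $\tau\neq 0$.
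\end{proof}

It remains to glue the cells and to smooth the result.

\begin{proof}[Proof of Theorems \ref{ThmUniv} and \ref{ThmMaps}]
We begin with necessity. For any $n\geq 1$, we have $h^0(L^{kd})/h^0(L^d)\to k^n$ as $d\to\infty$. So if $N<\sum k_j^n$, then $Nh^0(L^d)<\sum h^0(L^{k_jd})$ for large $d$. This rules out surjectivity. It also makes \eqref{chi} negative for $L^d$, which rules out unobstructed morphisms.

For sufficiency, restrict $F$ to a general subspace of dimension $\sum k_j^n$. The restriction is nonsingular by Bertini's theorem. The cases $k=2$ and $n=1$ of Theorem \ref{ThmUniv} now follow from Lemmas \ref{BSlem} and \ref{binary}. Its remaining cases are Theorem \ref{ThmMaps}(2) for $Y=\bb{P}^n$.

To prove Theorem \ref{ThmMaps}, we construct a regular zero over $S=\bigoplus_iH^0(Y,L^i)$. A regular zero of the restricted system is also one for $F$, so for this purpose we may assume \eqref{standing}.

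We claim that $Z^\circ(\s{P}_D)\neq\emptyset$ for every downward closed $D\subset\Lambda$. This is clear for $D=\emptyset$. Suppose that it holds for $D$, and let $v$ be minimal in $\Lambda\setminus D$. By Lemmas \ref{order}(2) and \ref{attach}, the restriction $Z^\circ(\s{P}_D)\to Z^\circ(\partial_vC_v)$ is smooth, so its image is a nonempty open set. By Lemma \ref{extend}, this set meets the image of $Z^\circ(C_v)$. We thus have zeros on $\s{P}_D$ and on $C_v$ which agree on the intersection $\partial_vC_v$. An element of a face ring vanishes if it vanishes on every cell, so these glue to a point of $Z^\circ(\s{P}_{D\cup\{v\}})$. This proves the claim. In particular $Z^\circ(\s{P})$ is nonempty, and its points are regular by Lemmas \ref{order}(1) and \ref{attach}.

The ring $S$ has the same basis as $R_{\s{P}}$, with $\chi_i^m\chi_{i'}^{m'}=\chi_{i+i'}^{m+m'}$ in all cases. Let $\psi:\bb{R}\to\bb{R}$ be the function which equals $a^2$ at each integer $a$ and is affine between consecutive integers. Put $\omega_i(m)=i\sum_{l=1}^n\psi(m_l/i)\in\bb{Z}$. Define a family of products on $S$ by
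\[
\chi_i^m\chi_{i'}^{m'}=\tau^{\,\omega_i(m)+\omega_{i'}(m')-\omega_{i+i'}(m+m')}\,\chi_{i+i'}^{m+m'}.
\]
By convexity the exponent is nonnegative, and it vanishes exactly when $m/i$ and $m'/i'$ lie in a common cell of $\s{P}$. So we get $R_{\s{P}}$ for $\tau=0$. For $\tau\neq 0$, rescaling the basis gives an isomorphism with $S$. The maps $\varphi\mapsto F(\varphi)$ thus form a polynomial family of maps between fixed vector spaces, and for $\tau=0$ there is a zero with surjective differential. By the implicit function theorem, there is such a zero for small $\tau\neq 0$. This is the desired regular zero $\varphi$ over $S$.

The map $F:S_1\otimes V\to\bigoplus_jS_{k_j}$ is a submersion at $\varphi$, so its image contains a Euclidean neighborhood of $0$. The image is also stable under $(g_j)\mapsto(\lambda^{k_j}g_j)$ for all $\lambda\in\bb{C}$. So the map is surjective, which proves (2).

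Since $\varphi$ is regular, it has no base point, and so it defines a point $f\in\Mor_L(Y,X)$. The Jacobian matrix and the Euler sequence give exact sequences
\[
0\to\s{E}\to L\otimes V\to\bigoplus_jL^{k_j}\to 0,\qquad 0\to\s{O}_Y\to\s{E}\to f^*T_X\to 0.
\]
Nonnegative powers of $L$ have no higher cohomology. Hence $H^1(f^*T_X)\cong H^1(\s{E})\cong Q_1=0$, and $H^i(f^*T_X)\cong H^i(\s{E})=0$ for $i\geq 2$. This proves (1).
\end{proof}

\end{document}
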